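# A Weyl law for Stark resonances in dimension two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the resonances of $-\Delta+Fx_1+V$ on $\mathbb R^d$, $d\ge2$, where $V$ is bounded and compactly supported. We prove that their number in the disc $|\lambda|\le r$ is asymptotic to $c_dF^{-d}r^{3d/2}/(\log r)^{d-1}$, with an explicit constant independent of $V$, and we find their limiting distribution in the plane. In odd dimensions this holds for every nonzero potential of one sign and all fields $F$ outside a set of Hausdorff dimension zero. It also holds for every nonzero real potential after excluding a zero-dimensional set of coupling constants. We prove an analogue in even dimensions, and a sharp upper bound valid for all $V$ and $F$. No smoothness or symmetry is assumed.

## 1. Introduction

Let $F>0$, let $V\in L^\infty(\mathbb R^d)$ have compact support, and put
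$$H_0=-\Delta+Fx_1,\qquad H=H_0+V .$$
Fix a ball $B=\{|x|<R\}$, $R\ge1$, containing $\operatorname{supp}V$. The cut-off resolvent $R_0(\lambda)=1_B(H_0-\lambda)^{-1}1_B$, $\operatorname{Im}\lambda>0$, extends to an entire family of compact operators on $L^2(B)$; see §2.

The *resonances* $\lambda_k$ are the poles of the continuation of $1_B(H-\lambda)^{-1}1_B$, that is, the points where $I+VR_0(\lambda)$ is not invertible. They are repeated according to the usual Gohberg–Sigal multiplicity
$$\frac1{2\pi i}\operatorname{tr}\oint (I+VR_0)^{-1}VR_0'\,d\lambda$$
(see [DZ, App. C]). Let $\mathcal N(r)=\#\{k:|\lambda_k|\le r\}$.

### Previous results

For $d=F=1$, Korotyaev [K1] proved $\mathcal N(r)=O(r^{3/2})$. For a class of potentials with a jump at the edge of the support, he also proved a lower bound of that order along a sequence of radii. In [K2] he obtained $\mathcal N(r)\sim\frac4{3\pi}r^{3/2}$ for a class of potentials with a power singularity at the edge. Those resonances lie along the two rays $\arg\lambda=0$ and $\arg\lambda=-2\pi/3$.

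For $d\ge2$, the counting results I know are semiclassical and local in energy. They are the $O(h^{-d})$ bound of Dimassi and Petkov [DP] and the Weyl laws for shape resonances in [Ka, KY]. To my knowledge the growth of $\mathcal N(r)$ has not been determined for any nonzero real potential.

Without a field and in odd dimensions, Zworski proved the sharp polynomial upper bound [Z2] and asymptotics for certain radial potentials [Z1]. Beyond the radial case, maximal growth and asymptotics are known for generic potentials, through work of Christiansen [C1], Dinh and Vu [DV] and Cunningham [Cu]. Asymptotics are also known for random potentials [Sj]. The generic asymptotics concern potentials filling a ball and are deduced from radial examples. General sharp lower bounds remain open [Cu].

### Results

From now on $d\ge2$. Put
$$L(r)=\frac{r^{3d/2}}{(\log r)^{d-1}},\qquad \Sigma=\{\zeta=|\zeta|e^{-i\theta}\ne0:\ 0<\theta<2\pi/3\}.$$
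Let $\nu$ be the measure on $\Sigma$ whose density with respect to area is
$$\frac2\pi\,\frac{(2/3)^{d-2}}{(d-2)!}\,|\zeta|^{\frac{3d}2-2}\sin^{d-2}\frac{3\theta}2 .$$
Its mass in the unit disc is
$$c_d=\frac2\pi\,\frac{(2/3)^d}{d\,(d-2)!}\int_0^\pi\sin^{d-2}t\,dt .$$

We say that *the Weyl law holds* for $(V,F)$ if
$$\lim_{r\to\infty}\frac1{L(r)}\sum_k\varphi(\lambda_k/r)=F^{-d}\int\varphi\,d\nu\qquad\text{for all }\varphi\in C_c(\mathbb C).\tag{1}$$
This implies $\mathcal N(r)\sim c_dF^{-d}L(r)$. For example,
$$\mathcal N(r)\sim\frac{4}{9F^2}\,\frac{r^3}{\log r}\quad(d=2),\qquad\mathcal N(r)\sim\frac{32}{81\pi F^3}\,\frac{r^{9/2}}{(\log r)^2}\quad(d=3).$$
Call $V$ a *Weyl potential* if (1) holds for all $F>0$ outside a set of Hausdorff dimension zero.

**Theorem A.** *Let $V\in L^\infty(\mathbb R^d)$ be real, compactly supported and nonzero.*

1. *If $d$ is odd and $V\ge0$ or $V\le0$, then $V$ is a Weyl potential.*
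2. *If $d$ is odd, then $gV$ is a Weyl potential for all $g\in\mathbb R$ outside a set of Hausdorff dimension zero.*
3. *If $d$ is even, then $V+g|V|$ is a Weyl potential for all $g\in\mathbb R$ outside a set of Hausdorff dimension zero. In particular, the conclusion of part 2 holds in even dimensions for potentials of one sign.*

**Theorem B.** *For every compactly supported $V\in L^\infty(\mathbb R^d;\mathbb C)$ and every $F>0$,*
$$\int_1^r\frac{\mathcal N(t)}t\,dt\le\Big(\frac{2c_d}{3d}+o(1)\Big)F^{-d}L(r).$$
*In particular $\mathcal N(r)=O(L(r))$.*

By Theorem A, the constant in Theorem B is sharp.

**Remarks.**

(a) The law does not depend on the size, shape or regularity of $V$. Unlike the one-dimensional law in [K2], it contains a logarithm, and the resonances fill a whole sector.

(b) Reality of $V$ is necessary, by an argument of Christiansen [C2]. Let $d\ge3$ and $V=(x_2+ix_3)1_{\{|x|<1\}}$. Rotations about the field axis conjugate the compact operator $VR_0(\lambda)$ to $e^{i\phi}VR_0(\lambda)$ for every real $\phi$. Its spectrum is therefore $\{0\}$, and $gV$ has no resonances for any $g$ or $F$.

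(c) I do not know whether the exceptional sets in Theorem A contain anything besides the values of $g$ for which the potential vanishes.

### Method

For $|\lambda|\asymp r$, the large part of $R_0(\lambda)$ solves the homogeneous equation and is controlled on a complex polydisc of radius almost $r$. Its singular values are therefore at most about $e^{M}r^{-2j}$, with $M=O(r^{3/2})$ and with the multiplicities of the spherical harmonics of degree $j$. This gives the upper bound (§3).

For the lower bound we dilate by a complex parameter. At certain unphysical values of that parameter the equation is real, while the Green function is still exponentially large. There a positivity argument shows that the upper bound is attained (§4). The upper bound is harmonic along a family of complex curves, and this lets us carry the equality back to physical fields (§5).

The use of subharmonicity in auxiliary parameters goes back to Christiansen [C1]. The use of positivity at unphysical points where the equation is real goes back to Lax and Phillips [LP].

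## 2. Preliminaries

For large $r$ put
$$\ell=\log r,\qquad n=\frac{r^{3/2}}\ell,\qquad q=n\log\ell,\qquad\rho=\frac r\ell,\qquad t_1=\frac{r^{1/2}}\ell .$$
Then $n\ll q\ll r^{3/2}$, and
$$\rho r^{1/2}=\rho^2/t_1=rt_1=n,\qquad n^{d-1}q=L(r)\,\frac{\log\ell}{\ell}.$$
Constants $C,c>0$ are independent of $r$, and all estimates are for $r$ large. Powers of $r$ are absorbed into $e^{Cn}$. We write $D_\rho=\{x\in\mathbb C^d:\max_i|x_i|<\rho\}$, $x=(x_1,x')$ and $x^2=\sum x_i^2$. Operators act on $L^2(B)$, and $X^t$ denotes the transpose, without conjugation.

### Standard tools

**(T1)** Let $\mu_j(X)$ be the singular values of a trace class operator, and put $\Lambda(X)=\sum_j\log(1+\mu_j(X))$. Then (see [S, SS])
$$\log|\det(I+X)|\le\Lambda(X),\qquad\Lambda(X_1+X_2)\le\Lambda(X_1)+\Lambda(X_2).$$
Horn's inequality gives
$$\Lambda(X_1X_2X_3)\le\sum_j\log\big(1+\|X_2\|\,\mu_j(X_1)\mu_j(X_3)\big).$$
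If $\|X\|\le\frac12$, then $\log|\det(I+X)|\ge-2\|X\|_1\ge-4\Lambda(X)$.

**(T2)** For polynomials of degree $O(n)$ in a fixed number of variables, the following norms are equivalent up to factors $e^{Cn}$:

- the Euclidean norm of the coefficients;
- the $C^2$ norm on a fixed real ball;
- the supremum norm, or the $L^2$ norm, on any subset of that ball whose measure is at least a fixed positive number.

This follows from the Remez inequality [BG]. In one variable, Chebyshev's inequality also gives $\max_{|t|\le1/\ell}|W|\ge e^{-Cq}\max_{|t|\le3}|W|$ for polynomials $W$ of degree $O(n)$.

**(T3)** (See [H, Thm. 4.1.9].) Let $u_j$ be subharmonic on a domain and locally uniformly bounded above. Then either $u_j\to-\infty$ locally uniformly, or a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $u$. Along such a subsequence, $u=\limsup u_j$ almost everywhere, and $u(z)\ge\limsup u_j(z_j)$ whenever $z_j\to z$.

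### The dilated Green function

For $(\zeta,\sigma)\in\mathbb C^2$ put
$$s=e^\sigma,\qquad P=-\Delta+s^3x_1-s^2\zeta,\qquad\phi(t)=t^3/12+\zeta t .$$
For $\tau$ on the Riemann surface of the logarithm, let $k(\tau)$ be the operator with kernel
$$k(\tau;x,y)=(4\pi\tau)^{-d/2}\exp\Big(-\frac{(x-y)^2}{4\tau}-\frac{s^3\tau(x_1+y_1)}2+\phi(s^2\tau)\Big).$$
Direct differentiation gives $\partial_\tau k=-P_xk=-P_yk$. For $|\arg\tau|\le\pi/2$,
$$k(\tau)=e^{\phi(s^2\tau)}\,e^{-s^3\tau x_1/2}\,1_Be^{\tau\Delta}1_B\,e^{-s^3\tau x_1/2}.\tag{2}$$

Define
$$G(\zeta,\sigma)=\int_\Gamma k(\tau)\,d\tau .$$
The contour $\Gamma$ leaves $0$ along $\arg\tau=0$ and goes to infinity along a ray on which
$$\arg(s^2\tau)=2\operatorname{Im}\sigma+\arg\tau=\alpha\in(\pi/6,\pi/2).$$
Since $\cos3\alpha<0$, the integral converges and does not depend on these choices. Locally in $\sigma$ one may use a fixed contour, so $G$ is an entire family of compact operators. Also $PGf=f$ in $B$ for all $f\in L^2(B)$.

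For real $\sigma$ we have
$$G(\zeta,\sigma)=R_0(\lambda)\qquad\text{with }F=s^3,\ \lambda=s^2\zeta .\tag{3}$$
Indeed, $k(it)=1_Be^{-it(H_0-\lambda)}1_B$ by the Avron–Herbst formula [AH]. Hence $R_0(\lambda)=\int_0^{i\infty}k\,d\tau$ for $\operatorname{Im}\lambda>0$. For $\lambda\in i\mathbb R_+$ large, (2) shows that $\|k(\tau)\|$ decays exponentially in $\pi/3\le\arg\tau\le\pi/2$, so the contour can be moved to $\Gamma$. Analytic continuation gives (3).

### The determinant

Fix $A>0$. Consider parameters and complex potentials $U\in L^\infty(B)$ with
$$|\zeta|\le Ar,\qquad|\operatorname{Re}\sigma|\le\ell/10,\qquad|\operatorname{Im}\sigma|\le A\ell,\qquad\|U\|_\infty\le A .\tag{4}$$
Let $\tau_0=r^{-6/5}$ and $K=\int_0^{\tau_0}k\,d\tau$. By (2), $\|K\|\le C\tau_0$. The kernel of $G-K$ is entire in all variables, so we may define
$$X=(I+UK)^{-1}U(G-K),\qquad\Phi_r(\zeta,\sigma;U)=\det(I+X).$$
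This function is holomorphic in $(\zeta,\sigma,U)$, and $I+UG=(I+UK)(I+X)$. Thus, for real $\sigma$, the zeros of $\Phi_r(\cdot,\sigma;U)$ in $|\zeta|<Ar$ are exactly the points $\lambda_k/s^2$, with multiplicity. Here the $\lambda_k$ are the resonances for the potential $U$ and the field $F=s^3$.

### Jets of solutions

Let $\mathcal A=\{\beta\in\mathbb N_0^d:\beta_1\le1\}$ and $\mathcal A_m=\{\beta\in\mathcal A:|\beta|\le m\}$.

**Lemma 1.** *Let $u$ be holomorphic near $0$ with $Pu=0$. If $\partial^\beta u(0)=0$ for all $\beta\in\mathcal A_m$, then $\partial^\beta u(0)=0$ for all $|\beta|\le m$.*

*Proof.* Differentiate $\partial_1^2u=-\Delta_{x'}u+(s^3x_1-s^2\zeta)u$ and use induction on $\beta_1$. ∎

The number of elements of $\mathcal A_m$ is
$$N_m=\frac{2m^{d-1}}{(d-1)!}+O\big((1+m)^{d-2}\big).$$
Put $\gamma=2^{2-d}/d!$. For $0\le\Xi\le Cn\ell$ and $\ell/2\le b\le2\ell$ it follows that
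$$\sum_{\beta\in\mathcal A}(\Xi-2b|\beta|)_+=2b\int_0^{\Xi/2b}N_{\lfloor t\rfloor}\,dt=\frac{\gamma\,\Xi^d}{b^{d-1}}+O(n^{d-1}\ell).\tag{5}$$

## 3. The upper bound

For $\alpha\in(\pi/6,\pi/2)$ put
$$M_\alpha(\zeta)=\max_{t\ge0}\operatorname{Re}\phi(te^{i\alpha})=\frac43\,\frac{\big(\operatorname{Re}(\zeta e^{i\alpha})\big)_+^{3/2}}{|\cos3\alpha|^{1/2}} .$$
Define $M(\zeta)=\frac43|\zeta|^{3/2}\sin\frac{3\theta}2$ on $\Sigma$, and $M(\zeta)=0$ elsewhere. For $\zeta\in\Sigma$, the choice $\alpha=(\pi-\theta)/2$ gives $M_\alpha(\zeta)=M(\zeta)$. For $\zeta\notin\overline\Sigma$, there is an $\alpha$ with $M_\alpha(\zeta)=0$.

**Proposition 2.** *Uniformly under (4), and for $\alpha$ in a compact subset of $(\pi/6,\pi/2)$,*
$$\log|\Phi_r(\zeta,\sigma;U)|\le\Lambda(X)\le\frac{\gamma\,M_\alpha(\zeta)^d}{(\ell-\operatorname{Re}\sigma)^{d-1}}+Cn^{d-1}q .$$

*Proof.* The three numbers $e^{i\alpha_0}$, $\alpha_0\in\{-\pi/3,\pi/3,\pi\}$, sum to zero. Choose $\alpha_0$ with $\operatorname{Re}(\zeta e^{i\alpha_0})\le0$. Then $\operatorname{Re}\phi(t)\le-|t|^3/12$ on the ray $\arg t=\alpha_0$.

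Let $\tau_1=r^{-3/5}$. Let $G_0$ be the integral of $k$ along $(0,\tau_1]$, then along $|\tau|=\tau_1$, then along the ray $\arg(s^2\tau)=\alpha_0$. Put $Z=G-G_0$. By (T1) we may estimate the contributions of $G_0-K$ and $Z$ separately.

*The term $G_0-K$.* Let $\delta=r^{-3/10}$, $y\in B$, $|\operatorname{Re}x|\le R+1$ and $|\operatorname{Im}x|\le\delta$. We bound the exponent of $k$ as follows.

- On $[\tau_0,\tau_1]$ we have $-\operatorname{Re}(x-y)^2/4\tau\le\delta^2/4\tau_0\le r^{3/5}$.
- For $|\tau|\ge\tau_1$ we have $|(x-y)^2/4\tau|\le Cr^{3/5}$.
- For $|\tau|\le\tau_1$ the other two terms are $O(r^{3/5})$.
- On the ray, with $t=s^2\tau$, their real part is at most $C|s||t|-|t|^3/12\le Cr^{3/5}-|t|^3/24$.

Thus $|(G_0-K)(x,y)|\le e^{Cr^{3/5}}$.

Cover $B$ by $O(\delta^{-d})$ disjoint cubes of side $c\delta$, and on each take the Taylor polynomial in $x$ of degree less than $p$. This approximates $G_0-K$ within $2^{-p}e^{Cr^{3/5}}$ by an operator of rank $O(\delta^{-d}p^d)$. Hence
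$$\mu_j(G_0-K)\le\exp(Cr^{3/5}-c\delta j^{1/d}).$$
The contribution to $\Lambda(X)$ is at most $C\delta^{-d}r^{3(d+1)/5}\le Cr^{6d/5}\le n^d$.

*The term $Z$.* Its contour runs from infinity to infinity, so $P_xZ=P_yZ=0$. In the variable $t=s^2\tau$,
$$Z(x,y)=s^{d-2}\int(4\pi t)^{-d/2}\exp\Big(-\frac{s^2(x-y)^2}{4t}-\frac{st(x_1+y_1)}2+\phi(t)\Big)dt .$$
We take the contour to come in along $\arg t=\alpha_0$, follow $|t|=t_1$, and leave along $\arg t=\alpha$.

Let $\rho_s=\rho/|s|$ and $x,y\in D_{\rho_s}$. The first two terms in the exponent are bounded by $Cn+\rho|t|$. On the arc $|\phi|\le Cn$, and on the rays $\operatorname{Re}\phi\le M_\alpha(\zeta)$. For a large constant $C_1$ and $|t|\ge C_1r^{1/2}$ on the rays, we have $\operatorname{Re}\phi+\rho|t|\le-c|t|^3$. Therefore
$$|Z|\le e^{M_\alpha(\zeta)+Cn}\quad\text{on }D_{\rho_s}\times D_{\rho_s}.\tag{6}$$

Consider the Hardy space of $D_{\rho_s}$, with orthonormal basis $(x/\rho_s)^\beta$, $\beta\in\mathbb N_0^d$. Let $\iota$ be the orthogonal projection onto the closed subspace $\{Pu=0\}$, followed by restriction to $B$. Since $Z$ solves the equation in both variables, $Z=\iota\,\mathbf c\,\iota^t$, where $\mathbf c$ is the coefficient matrix of $Z$ in this basis. By Parseval's identity, $\|\mathbf c\|$ is at most the bound in (6).

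If $u$ has Hardy norm $1$ and its Taylor series starts in degree at least $m$, then $\sup_B|u|\le C(2R/\rho_s)^m$. By Lemma 1, such solutions form a subspace of codimension at most $N_{m-1}$ among all solutions. So the singular values of $\iota$ are dominated by the list $C(2R/\rho_s)^{|\beta|}$, $\beta\in\mathcal A$.

Put $b=\log(\rho_s/2R)=\ell-\operatorname{Re}\sigma+O(\log\ell)$. By (T1), the contribution of $Z$ to $\Lambda(X)$ is at most
$$\sum_{\beta\in\mathcal A}\log\big(1+e^{M_\alpha(\zeta)+Cn-2b|\beta|}\big).$$
The proposition follows from $\log(1+e^y)\le y_++e^{-|y|}$ and (5). ∎

## 4. Points where the upper bound is attained

Fix $a>0$ and $A>0$. In this section $\kappa>0$, $\zeta$ and $\sigma$ satisfy
$$\tfrac43\kappa^3=ar^{3/2},\qquad\zeta=\kappa^2e^{-i\pi/3},\qquad\sigma\in i\big(\tfrac{2\pi}3+2\pi\mathbb Z\big),\quad|\sigma|\le A\ell .\tag{7}$$
We write $M=M(\zeta)=\frac43\kappa^3$. At these points $s^3=1$ and $s^2\zeta=-\kappa^2$. So the operator
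$$P=-\Delta+x_1+\kappa^2$$
is real. With $\alpha=\pi/3$, the contour $\Gamma$ ends on a ray with $\arg\tau\in-\pi+4\pi\mathbb Z$.

**Proposition 3.** *Let $V$ be as in Theorem A, and assume one of the following:*

- *(a) $d$ is odd, $V$ has one sign, and $U=V$;*
- *(b) $d$ is odd and $U=iV$;*
- *(c) $d$ is even and $U=V+i|V|$.*

*Then at the points (7),*
$$\log|\Phi_r(\zeta,\sigma;U)|\ge\gamma a^dL(r)-Cn^{d-1}q .$$

The proof occupies the rest of this section.

### Step 1. Splitting the Green function

Let $G_+=\int_0^{2\kappa}k\,d\tau$. For $0<\tau\le2\kappa$, formula (2) gives
$$0\le k(\tau)\le e^{-\kappa^2\tau/2},\qquad\operatorname{tr}k(\tau)\le C\tau^{-d/2}e^{-\kappa^2\tau/2}.$$
Hence
$$0\le G_+\le2\kappa^{-2},\qquad\|G_+-K\|_1\le Cr^{3d/5}.\tag{8}$$

Let $G_1$ be the integral of $k$ along $\tau=2\kappa+te^{i\pi/3}$, $t\ge0$. On this ray
$$\operatorname{Re}(\tau^3/12-\kappa^2\tau)=-M-\kappa t^2/4-t^3/12,$$
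so $|G_1|\le e^{-M+Cn}$ on $D_\rho\times D_\rho$.

In this section put $Z=G-G_+-G_1$. Its kernel is symmetric and entire, and $P_xZ=P_yZ=0$. Deform its contour to come in along $\arg\tau=\pi/3$, follow $|\tau|=t_1$ for $O(\ell)$ turns, and leave along the final ray of $\Gamma$. The first two pieces give a kernel $S$. The last gives $\vartheta E$, where $\vartheta=-i^d$ and
$$E(x,y)=\int_{t_1}^\infty(4\pi t)^{-d/2}\exp\Big(\frac{(x-y)^2}{4t}+\frac{t(x_1+y_1)}2+\kappa^2t-\frac{t^3}{12}\Big)dt .$$
The estimates that led to (6) give
$$Z=\vartheta E+S,\qquad|E|\le e^{M+Cn},\quad|S|\le e^{Cn}\quad\text{on }D_\rho\times D_\rho.\tag{9}$$
The kernel $E$ is symmetric, and real for real $x,y$.

### Step 2. The jets of $E$ are nondegenerate

Let $1\le m\le an$ and put $J_\beta u=\kappa^{-|\beta|}\partial^\beta u(0)$. Since $\kappa\rho\asymp n$, Cauchy's inequalities give
$$|J_\beta u|\le e^{Cn}\sup_{D_\rho}|u|\qquad(|\beta|\le m).\tag{10}$$
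Let $\mathbf E=(J^x_\beta J^y_{\tilde\beta}E)_{\beta,\tilde\beta\in\mathcal A_m}$. This is a real symmetric matrix.

**Lemma 4.** *Uniformly for $m\le an$, we have $\|\mathbf E^{-1}\|\le e^{-M+Cq}$.*

*Proof.* We first separate variables. Insert
$$e^{(x-y)^2/4t}=(t/\pi)^{d/2}\int_{\mathbb R^d}e^{-t|\xi|^2+\xi\cdot(x-y)}\,d\xi$$
into the definition of $E$. Write $\xi=(\xi_1,\eta)$, $b_1=t/2+\xi_1$ and $b_2=t/2-\xi_1$. Then
$$E(x,y)=(2\pi)^{-d}\int_{b_1+b_2>t_1}e^{\eta\cdot(x'-y')+b_1x_1+b_2y_1+\Theta}\,db_1\,db_2\,d\eta,$$
where
$$\Theta=(\kappa^2-|\eta|^2)(b_1+b_2)-\frac{b_1^3+b_2^3}3=\kappa^2t-\frac{t^3}{12}-t|\xi|^2 .$$

Replace the domain of integration by $\{b_1,b_2>0,\ |\eta|\le\kappa/2\}$. We estimate the change on $D_\rho\times D_\rho$. The added region has $t\le t_1$ and contributes at most $e^{Cn}$. On the removed region $\Theta\le2M/3$, for the following reasons.

- If $b_1\le0$, then $b_2>|b_1|$ and $\Theta\le\int_{|b_1|}^{b_2}(\kappa^2-b^2)\,db\le M/2$. The case $b_2\le0$ is symmetric.
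- If $|\eta|>\kappa/2$, then $\Theta\le\frac34\kappa^2t-t^3/12\le(3/4)^{3/2}M<2M/3$.

So the removed region contributes at most
$$e^{M/3}\int_{t>t_1}\int_{\mathbb R^d}e^{\Theta/2+C\rho(t+|\xi|)}\,d\xi\,dt\le e^{5M/6+Cn}.$$

Put $Y(z)=\int_0^\infty e^{bz-b^3/3}\,db$, so that $Y''=zY+1$. We have shown that on $D_\rho\times D_\rho$
$$E(x,y)=(2\pi)^{-d}\int_{|\eta|\le\kappa/2}e^{\eta\cdot(x'-y')}\,Y(x_1+\kappa^2-\eta^2)\,Y(y_1+\kappa^2-\eta^2)\,d\eta+O(e^{5M/6+Cn}).$$

Let $p=(p_\beta)_{\beta\in\mathcal A_m}$ be a real unit vector, and write $\beta=(\beta_1,\beta')$. Put $\hat p_\beta=(-1)^{|\beta'|}p_\beta$, and for $v\in\mathbb R^{d-1}$ put
$$p_0(v)=\sum_{\beta_1=0}p_\beta v^{\beta'},\qquad p_1(v)=\sum_{\beta_1=1}p_\beta v^{\beta'} .$$
By (10),
$$p^t\mathbf E\hat p=\frac{\kappa^{d-1}}{(2\pi)^d}\int_{|v|\le1/2}f(v)^2\,dv+O(e^{5M/6+Cn}),\tag{11}$$
where
$$f(v)=p_0(v)\,Y\big(\kappa^2(1-v^2)\big)+p_1(v)\,\kappa^{-1}Y'\big(\kappa^2(1-v^2)\big).$$
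It therefore suffices to prove
$$\int_{|v|\le1/2}f^2\,dv\ge e^{M-Cq}.\tag{12}$$

We must limit the cancellation between the two terms of $f$. We do so by eliminating $Y'$, as in Siegel's method in transcendence theory.

By (T2) there is a unit vector $e\in\mathbb R^{d-1}$ such that the polynomial
$$\psi(t)=\psi_0(t)+i\psi_1(t)=p_0(te)+ip_1(te)$$
satisfies $\max_{[-1,1]}|\psi|\ge e^{-Cn}$. Put
$$Y_0(t)=Y(\kappa^2(1-t^2)),\qquad Y_1(t)=\kappa^{-1}Y'(\kappa^2(1-t^2)),\qquad\hbar=\frac1{2\kappa^3}.$$
Then $\hbar Y_0'=-tY_1$ and $\hbar Y_1'=-t(1-t^2)Y_0-t\kappa^{-2}$. For $f_e(t)=f(te)=\psi_0Y_0+\psi_1Y_1$ we obtain
$$\hbar\psi_1f_e'-(\hbar\psi_1'-t\psi_0)f_e=WY_0-t\kappa^{-2}\psi_1^2,\tag{13}$$
where $W$ is the polynomial
$$W=t\big(\psi_0^2+(t^2-1)\psi_1^2\big)+\hbar(\psi_0'\psi_1-\psi_0\psi_1').$$

We have $|\psi_0'\psi_1-\psi_0\psi_1'|=|\psi|^2\,|\operatorname{Im}(\psi'/\psi)|$. Each root of $\psi$ contributes at most $\pi$ to $\int_{\mathbb R}|\operatorname{Im}(\psi'/\psi)|\,dt$. So $|\operatorname{Im}(\psi'/\psi)|\le2\pi m$ on a subset of $[2,3]$ of measure at least $1/2$. Since $\hbar m\to0$, we have $W\ge|\psi|^2$ on that subset.

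By (T2), $\max_{[2,3]}|W|\ge e^{-Cn}$. Hence $|W(t_*)|\ge e^{-Cq}$ at some real point with $|t_*|\le1/\ell$.

Integrating over $b\in[\sqrt z,\sqrt z+1]$ gives $Y(z)\ge\exp(\frac23z^{3/2}-\sqrt z-\frac13)$ for $z>0$. Thus $Y_0(t_*)\ge e^{M/2-Cn}$, and (13) yields
$$|f_e(t_*)|+|f_e'(t_*)|\ge e^{M/2-Cq}.$$
On the other hand, $\|f\|_{C^2(|v|\le1/2)}\le e^{M/2+Cn}$. By Taylor's formula, $|f|\ge e^{M/2-C'q}$ on some ball of radius $e^{-C'q}$ near $t_*e$. This proves (12). ∎

### Step 3. Reduction to a finite matrix

Define the matrix $\mathbf Z$ from $Z$ as $\mathbf E$ was defined from $E$. By (9), (10) and Lemma 4,
$$\|\mathbf Z-\vartheta\mathbf E\|\le e^{Cn},\qquad\|\mathbf Z\|\le e^{M+Cn},\qquad\|\mathbf Z^{-1}\|\le e^{-M+Cq}.\tag{14}$$
Define maps $\mathcal Z,\mathcal E:\mathbb C^{\mathcal A_m}\to L^2(B)$ by
$$\mathcal Zp=\sum_\beta p_\beta J_\beta^yZ,\qquad\mathcal Ep=\sum_\beta p_\beta J^y_\beta E .$$
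The map $\mathcal E$ commutes with complex conjugation, and $\|\mathcal Z-\vartheta\mathcal E\|\le e^{Cn}$.

The kernel of $Z-\mathcal Z\mathbf Z^{-1}\mathcal Z^t$ is bounded by $e^{M+Cq}$ on $D_\rho\times D_\rho$. In each variable it solves $Pu=0$ and is annihilated by all $J_\beta$, $\beta\in\mathcal A_m$. Apply Lemma 1 and the Schwarz lemma in each variable. On $D_{2R}\times D_{2R}$ the kernel is then at most
$$e^{M+Cq}(2R/\rho)^{2m}\le e^{M-2m\ell+C'q}.$$

We now fix
$$m=\Big\lceil\frac{M+(C'+1)q}{2\ell}\Big\rceil=\Big(\frac a2+o(1)\Big)n,$$
so that the last bound is at most $e^{-q}$. Put $G'=G-\mathcal Z\mathbf Z^{-1}\mathcal Z^t$. The kernel of $G'-G_+$ is holomorphic and bounded by $2e^{-q}$ on $D_{2R}\times D_{2R}$. Expanding it in monomials bounds its trace norm. Since also $P\mathcal Z=0$, we have
$$\|G'-G_+\|_1\le Ce^{-q},\qquad\|G'\|=o(1),\qquad PG'=I\ \text{ in }B.\tag{15}$$

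Let $T=(I+UG')^{-1}U$, so that $\|T\|\le C$. Then $I+UG=(I+UG')(I+T\mathcal Z\mathbf Z^{-1}\mathcal Z^t)$, and therefore
$$\Phi_r=\det\big(I+(I+UK)^{-1}U(G'-K)\big)\cdot\frac{\det\mathbf M}{\det\mathbf Z},\qquad\mathbf M=\mathbf Z+\mathcal Z^tT\mathcal Z .\tag{16}$$
By (8), (15) and (T1), the first factor has modulus at least $\exp(-Cr^{3d/5})$.

### Step 4. Positivity

Let $\mathbf D=\operatorname{diag}(r^{-|\beta|})_{\beta\in\mathcal A_m}$.

**Lemma 5.** *Let $p\in\mathbb C^{\mathcal A_m}$ and $u=\mathcal Ep$. Then*
$$\|u\|\ge e^{-Cn}|\mathbf D\mathbf Ep|\ge e^{M/2-Cq}|p| .$$
*Moreover, there is a polynomial $Q$ of degree at most $2m$ with $\sup_B|u-Q|\le e^{-M/4}\|u\|$.*

*Proof.* We have $|u|\le e^{M+Cn}|p|$ on $D_\rho$. So its Taylor polynomial $Q$ of degree $2m$ satisfies
$$\sup_B|u-Q|\le e^{M+Cn}(R/\rho)^{2m}|p|\le e^{Cq}|p| .$$
For $\beta\in\mathcal A_m$, the coefficient of $x^\beta$ in $Q$ is $\kappa^{|\beta|}(\mathbf Ep)_\beta/\beta!$. Also $\kappa^{|\beta|}/\beta!\ge(\kappa/m)^{|\beta|}\ge r^{-|\beta|}$. By (T2) and Lemma 4,
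$$\|Q\|\ge e^{-Cn}|\mathbf D\mathbf Ep|\ge e^{M-m\ell-Cq}|p|\ge e^{M/2-C'q}|p| .$$
Both assertions follow, since $q=o(M)$. ∎

Put $\omega=\pm1$ in case (a), according to the sign of $V$. Put $\omega=1$ in case (b), and $\omega=-i$ in case (c). In all three cases
$$\operatorname{Re}(\omega/\vartheta)=0.\tag{17}$$
This is the only place where the parity of $d$ is used.

**Lemma 6.** *For every $u$ in the range of $\mathcal E$,*
$$\operatorname{Re}\big(\omega\langle Tu,u\rangle\big)\ge e^{-Cn}\|u\|^2 .$$

*Proof.* Normalize $\|u\|=1$, and take $Q$ from Lemma 5. Put $f=Tu$, so that $f=U(u-G'f)$.

*Cases (a) and (c).* Here $\operatorname{Re}(\omega U)\ge|U|/2$. Since $\|f\|\le2\|Uu\|$,
$$\Big|\langle f,u\rangle-\int U|u|^2\Big|\le2\|G'\|\,\|Uu\|^2=o(1)\int|U||u|^2 .$$
Now $|U|\ge c$ on a fixed set of positive measure. By (T2) applied to $Q$, we get $\int|U||u|^2\ge e^{-Cn}$, which proves the claim.

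*Case (b).* The number $\langle f,u-G'f\rangle=i\int V|u-G'f|^2$ is purely imaginary. Using (15) and $0\le G_+\le1$, we obtain
$$\operatorname{Re}\langle f,u\rangle=\operatorname{Re}\langle f,G'f\rangle\ge\|G_+f\|^2-Ce^{-q}\ge\tfrac12\|G'f\|^2-C'e^{-q}.$$
Since $q/n\to\infty$, it suffices to prove $\|G'f\|\ge e^{-Cn}$.

By (15), $(P+iV)G'f=iVu$ in $B$. Hence
$$\Big|\int Vu\chi\Big|\le\|G'f\|\,\|(P+iV)\chi\|\qquad\text{for all }\chi\in C_c^\infty(B).\tag{18}$$
Let $\chi_\delta$ be a standard mollifier. We have $V*\chi_\delta\to V$ almost everywhere. So there are $c,\delta_0>0$ and a compact set $\mathcal K\subset B$ of positive measure, all independent of $r$, such that $|V*\chi_\delta|\ge c$ on $\mathcal K$ for all $\delta<\delta_0$.

By (T2), there is $x_0\in\mathcal K$ with $|Q(x_0)|\ge e^{-Cn}$, and $|\nabla Q|\le e^{Cn}$ on $B$. Take $\chi=\chi_\delta(x_0-\cdot)$ with $\delta=e^{-C_1n}$ and $C_1$ large. Then
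$$\Big|\int Vu\chi\Big|\ge c|Q(x_0)|-C\delta e^{Cn}-Ce^{-M/4}\ge e^{-C_2n},$$
while $\|(P+iV)\chi\|\le e^{C_3n}$. By (18), $\|G'f\|\ge e^{-(C_2+C_3)n}$. ∎

### Step 5. Proof of Proposition 3

Let $u=\mathcal Ep$. By (14) and the bound on $\mathcal Z-\vartheta\mathcal E$,
$$\frac\omega{\vartheta^2}\langle\mathbf Mp,p\rangle=\frac\omega\vartheta\langle\mathbf Ep,p\rangle+\omega\langle Tu,u\rangle+O\big(e^{Cn}(|p|^2+|p|\,\|u\|)\big).$$
The first term on the right is purely imaginary by (17). By Lemma 5, the error is at most $e^{-M/2+Cq}\|u\|^2$. Lemmas 5 and 6 therefore give the inequality of Hermitian matrices
$$\operatorname{Re}(\omega\vartheta^{-2}\mathbf M)\ge e^{-Cn}\,\mathbf E\mathbf D^2\mathbf E .$$

A matrix $\mathbf N$ with positive definite real part satisfies $|\det\mathbf N|\ge\det\operatorname{Re}\mathbf N$. To see this, multiply it on both sides by $(\operatorname{Re}\mathbf N)^{-1/2}$, which gives $I$ plus a skew-Hermitian matrix. Using also Lemma 4, (14), and $M\le2m\ell\le M+Cq$, we get
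$$\log\Big|\frac{\det\mathbf M}{\det\mathbf Z}\Big|\ge\sum_{\beta\in\mathcal A_m}(M-2\ell|\beta|)-CN_mq\ge\sum_{\beta\in\mathcal A}(M-2\ell|\beta|)_+-C'n^{d-1}q .$$
Now (5) and (16) prove the proposition. ∎

## 5. Return to physical fields

For a positive measure $\mathfrak m$ on $\mathbb C$ and $\varepsilon>0$, put
$$I_\varepsilon(\mathfrak m)=\sup_{z'}\int|z-z'|^{-\varepsilon}\,d\mathfrak m(z).$$
Call a compactly supported measure a *Frostman measure* if $I_\varepsilon(\mathfrak m)<\infty$ for some $\varepsilon>0$. By Frostman's lemma [Ma, Thm. 8.8], a Borel subset of $\mathbb R$ has Hausdorff dimension zero if it is null for every Frostman measure on $\mathbb R$.

**Lemma 7.** *Let $\Omega\subset\mathbb C$ be a domain, $\mathcal K\subset\Omega$ a compact set, and $\varepsilon>0$. There are $c,C>0$ with the following property. If $v\le0$ is subharmonic on $\Omega$, $\max_{\mathcal K}v\ge-\delta$, and $\mathfrak m$ is supported in $\mathcal K$, then*
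$$\mathfrak m\{v<-t\}\le Ce^{-ct/\delta}I_\varepsilon(\mathfrak m)\qquad(t>0).$$

*Proof.* We may take $\delta=1$. By (T3), these functions $v$ are bounded in $L^1_{\rm loc}(\Omega)$. Fix an open set $\Omega'$ with $\mathcal K\subset\Omega'\Subset\Omega$. The Riesz mass of $v$ in $\Omega'$ is at most a constant $C_1$. The harmonic part of the Riesz decomposition in $\Omega'$ is bounded in $L^1(\Omega')$, hence uniformly on $\mathcal K$. Therefore
$$-v(z)\le C+C_1\int\log\frac{\operatorname{diam}\Omega'}{|z-z'|}\,d\pi(z')\qquad(z\in\mathcal K)$$
for some probability measure $\pi$ on $\Omega'$. Jensen's inequality gives $\int e^{-\varepsilon v/C_1}d\mathfrak m\le CI_\varepsilon(\mathfrak m)$, and Markov's inequality finishes the proof. ∎

The map $\zeta\mapsto w=\frac43i\zeta^{3/2}$ takes $\Sigma$ conformally onto $\{\operatorname{Re}w>0\}$, and $\operatorname{Re}w=M(\zeta)$. Denote its inverse by $\zeta(w)$. Let
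$$\mathcal W=\{a+ib:\ a,b\in\mathbb Q,\ a>0\}.$$
From now on take $r_j=e^j$, so that $\ell=j$.

For $w=a+ib\in\mathcal W$, fix numbers $y_j\in j^{-1}(\frac{2\pi}3+2\pi\mathbb Z)$ with $y_j\to b/a$. On the rectangle
$$\Omega_w=\{|\operatorname{Re}z|<1/10,\ |\operatorname{Im}z|<|b|/a+1\}$$
consider the holomorphic curve
$$\zeta=r_j\,\zeta\big(a(1-z+iy_j)\big),\qquad\sigma=jz .$$
Let $\Psi_j^w(z;U)$ be the value of $L(r_j)^{-1}\log|\Phi_{r_j}(\zeta,\sigma;U)|$ on this curve. It is subharmonic in $z$.

On the curve, (4) holds for some $A$ independent of $j$, and $\zeta/r_j$ stays in a compact subset of $\Sigma$. Moreover
$$M(\zeta)=ar_j^{3/2}(1-\operatorname{Re}z),\qquad\ell-\operatorname{Re}\sigma=j(1-\operatorname{Re}z).$$
So the bound of Proposition 2 is *harmonic* along the curve:
$$\Psi_j^w(z;U)\le\gamma a^d(1-\operatorname{Re}z)+C\,\frac{\log j}j.\tag{19}$$
This holds uniformly for $z\in\Omega_w$ and bounded $U$. The point $z=iy_j$ corresponds to a point of the form (7).

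Call $U$ *extremal* if, for every $w=a+ib\in\mathcal W$,
$$\Psi_j^w(iy_j;U)\ge\gamma a^d-j^{-1/2}\quad\text{for all large }j.\tag{20}$$

**Lemma 8.** *Let $V$ be as in Theorem A. Put $V_g=gV$ if $d$ is odd and $V_g=V+g|V|$ if $d$ is even. Then $V_g$ is extremal for all real $g$ outside a set of Hausdorff dimension zero. If $d$ is odd and $V$ has one sign, then $V$ itself is extremal.*

*Proof.* The last assertion follows from Proposition 3(a).

For the first, fix $w\in\mathcal W$ and a Frostman measure $\mathfrak m$ on $\mathbb R$. Fix an open disc containing $i$ and $\operatorname{supp}\mathfrak m$. By (19), the function
$$g\mapsto\Psi_j^w(iy_j;V_g)-\gamma a^d-Cj^{-1}\log j$$
is subharmonic and nonpositive on this disc. By Proposition 3(b) or (c), its value at $g=i$ is at least $-C'j^{-1}\log j$.

By Lemma 7, the set of $g$ for which the $j$-th inequality in (20) fails has $\mathfrak m$-measure at most $C\exp(-cj^{1/2}/\log j)$. This is summable in $j$. By the Borel–Cantelli lemma, the Borel set of $g$ for which it fails infinitely often is $\mathfrak m$-null. As $\mathfrak m$ is arbitrary, that set has dimension zero. Take the union over the countable set $\mathcal W$. ∎

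**Lemma 9.** *Let $U$ be extremal. Then, for all real $\sigma$ outside a set of Hausdorff dimension zero,*
$$\lim_{j\to\infty}\Psi_j^w(\sigma/j;U)=\gamma(\operatorname{Re}w)^d\qquad\text{for every }w\in\mathcal W.\tag{21}$$

*Proof.* Fix $w$, and let $v_j$ be the left side of (19) minus the right side. Then $v_j\le0$ is subharmonic on $\Omega_w$, and $v_j(iy_j)\ge-2j^{-1/2}$ for large $j$.

Let $\mathfrak m$ be a Frostman measure on $\mathbb R$. Its image under $\sigma\mapsto\sigma/j$ is supported near $0$ and has $I_\varepsilon$ equal to $j^\varepsilon I_\varepsilon(\mathfrak m)$. Lemma 7 gives
$$\mathfrak m\{\sigma:\ v_j(\sigma/j)<-j^{-1/4}\}\le Cj^\varepsilon\exp(-cj^{1/4}).$$
This is summable, and we conclude as in Lemma 8. ∎

## 6. Proofs of the theorems

Put $h=\gamma M^d$ on $\mathbb C$. Since $d\ge2$, the gradient of $h$ is locally Lipschitz, so $\Delta h$ has no singular part. On $\Sigma$, the function $M$ is harmonic and $|\nabla M|^2=4|\zeta|$. Thus
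$$\frac1{2\pi}\Delta h=\frac2\pi\,\gamma\,d(d-1)\,|\zeta|\,M^{d-2}\,1_\Sigma=\nu.\tag{22}$$

Fix a potential $U$ and a real $\sigma$. Let $\lambda_k$ be the resonances for $U$ and $F=s^3$, and put
$$u_r(\zeta)=L(r)^{-1}\log|\Phi_r(r\zeta,\sigma;U)| .$$
On any fixed disc, $u_r$ is defined and subharmonic for large $r$, and
$$\frac1{2\pi}\Delta u_r=\frac1{L(r)}\sum_k\delta_{\lambda_k/(s^2r)}.\tag{23}$$

**Lemma 10.** *Every sequence $r\to\infty$ has a subsequence along which $u_r$ converges in $L^1_{\rm loc}(\mathbb C)$ to a subharmonic function $u$. Every such limit satisfies $u\le h$ on $\mathbb C$ and $u=0$ outside $\Sigma$.*

*Proof.* By Proposition 2, the $u_r$ are locally uniformly bounded above, and $\limsup u_r\le h$ off $\partial\Sigma$.

By (3), $\|G(ir,\sigma)\|\le(s^2r)^{-1}$, so $\|X\|\le\frac12$ at that point. Also $M_\alpha(ir)=0$, so $\Lambda(X)=o(L(r))$ there. By (T1), $u_r(i)\to0$.

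Now (T3) gives a convergent subsequence. Every limit has $u(i)\ge0$, and $u\le h$ almost everywhere, hence everywhere. By the maximum principle, $u=0$ on the connected open set $\mathbb C\setminus\overline\Sigma$. Upper semicontinuity and $u\le h$ give $u=0$ on $\partial\Sigma$ as well. ∎

### Proof of Theorem A

By Lemma 8, it suffices to show that every extremal $U$ is a Weyl potential. By Lemma 9, it then suffices to prove (1) for $F=e^{3\sigma}$ when (21) holds.

Let $u$ be any subsequential limit of $u_{r_j}$. For $w=a+ib\in\mathcal W$ we have
$$\Psi_j^w(\sigma/j;U)=u_{r_j}(\zeta_j),\qquad\text{where }\zeta_j=\zeta\big(a(1-\sigma/j+iy_j)\big)\to\zeta(w).$$
By (21) and (T3), $u(\zeta(w))\ge\gamma a^d=h(\zeta(w))$. The points $\zeta(w)$ are dense in $\Sigma$, and $u$ is upper semicontinuous. So $u\ge h$ on $\Sigma$, and Lemma 10 gives $u=h$ everywhere.

Hence $u_{r_j}\to h$ in $L^1_{\rm loc}$. By (22) and (23),
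$$\frac1{L(r_j)}\sum_k\delta_{\lambda_k/(s^2r_j)}\longrightarrow\nu$$
against all functions in $C_c(\mathbb C)$.

Finally, take any sequence $r\to\infty$, and write $r=c(r)s^2r_j$ with $j=j(r)$ and $c(r)\in[1,e]$. Pass to a subsequence on which $c(r)\to c$. Then $L(r)/L(r_j)\to F^dc^{3d/2}$. By the homogeneity of $\nu$,
$$\frac1{L(r)}\sum_k\varphi(\lambda_k/r)\longrightarrow F^{-d}c^{-3d/2}\int\varphi(\zeta/c)\,d\nu(\zeta)=F^{-d}\int\varphi\,d\nu .$$
This proves (1). ∎

### Proof of Theorem B

Take $U=V$ and $s^3=F$, and put $\mathcal N_1(t)=\mathcal N(s^2t)$. Consider a subsequence along which $u_r\to u$ as in Lemma 10. Let $n_u(t)$ be the mass of $\Delta u/2\pi$ in $\{|\zeta|\le t\}$. By (23),
$$\limsup\frac{\mathcal N_1(rt)}{L(r)}\le n_u(t).$$
Every sequence has such a subsequence, so $\mathcal N_1(r)=O(L(r))$. Consequently, for each $\varepsilon>0$,
$$\int_1^{\varepsilon r}\frac{\mathcal N_1(t)}t\,dt\le\big(C\varepsilon^{3d/2}+o(1)\big)L(r).$$

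Apply Fatou's lemma on $[\varepsilon r,r]$ and let $\varepsilon\to0$. Since $u(0)=h(0)=0$, Jensen's formula for $u$ and for $h$ gives, along the subsequence,
$$\limsup\frac1{L(r)}\int_1^r\frac{\mathcal N_1(t)}t\,dt\le\int_0^1\frac{n_u(t)}t\,dt=\frac1{2\pi}\int_0^{2\pi}u(e^{i\theta})\,d\theta\le\frac1{2\pi}\int_0^{2\pi}h(e^{i\theta})\,d\theta=\frac{2c_d}{3d}.$$
The bound does not depend on the subsequence, and $L(r/s^2)\sim F^{-d}L(r)$. This proves the theorem. ∎

## References

[AH] J. Avron, I. Herbst, *Spectral and scattering theory of Schrödinger operators related to the Stark effect*, Comm. Math. Phys. 52 (1977).

[BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in $n$ variables*, Math. USSR Izv. 7 (1973).

[C1] T. Christiansen, *Several complex variables and the distribution of resonances in potential scattering*, Comm. Math. Phys. 259 (2005).

[C2] T. Christiansen, *Schrödinger operators with complex-valued potentials and no resonances*, Duke Math. J. 133 (2006).

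[Cu] T. Cunningham, *Schrödinger operators with generic potentials achieve maximal resonance density*, arXiv:2606.09358.

[DP] M. Dimassi, V. Petkov, *Spectral shift function and resonances for non-semi-bounded and Stark Hamiltonians*, J. Math. Pures Appl. 82 (2003).

[DV] T.-C. Dinh, D.-V. Vu, *Asymptotic number of scattering resonances for generic Schrödinger operators*, Comm. Math. Phys. 326 (2014); arXiv:1207.4273.

[DZ] S. Dyatlov, M. Zworski, *Mathematical Theory of Scattering Resonances*, AMS, 2019.

[H] L. Hörmander, *The Analysis of Linear Partial Differential Operators I*, Springer, 1983.

[Ka] K. Kameoka, *Semiclassical study of shape resonances in the Stark effect*, J. Spectr. Theory 11 (2021), 677–708.

[KY] K. Kameoka, N. Yoshida, *Semiclassical shape resonances for magnetic Stark Hamiltonians*, arXiv:2603.27196.

[K1] E. Korotyaev, *Resonances for 1d Stark operators*, J. Spectr. Theory 7 (2017), 699–732.

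[K2] E. Korotyaev, *Asymptotics of resonances for 1d Stark operators*, arXiv:1705.08072.

[LP] P. Lax, R. Phillips, *Decaying modes for the wave equation in the exterior of an obstacle*, Comm. Pure Appl. Math. 22 (1969).

[Ma] P. Mattila, *Geometry of Sets and Measures in Euclidean Spaces*, Cambridge University Press, 1995.

[S] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., AMS, 2005.

[Sj] J. Sjöstrand, *Weyl law for semi-classical resonances with randomly perturbed potentials*, arXiv:1111.3549.

[SS] E. Seiler, B. Simon, *An inequality among determinants*, Proc. Nat. Acad. Sci. USA 72 (1975).

[Z1] M. Zworski, *Sharp polynomial bounds on the number of scattering poles of radial potentials*, J. Funct. Anal. 82 (1989).

[Z2] M. Zworski, *Sharp polynomial bounds on the number of scattering poles*, Duke Math. J. 59 (1989).
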